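\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Unbounded wandering domains and Fabry gaps]{Unbounded wandering domains of entire functions with Fabry gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An entire function of finite order with Fabry gaps is known to have only bounded Fatou components, provided that its growth is sufficiently regular. We show that the regularity hypothesis cannot be removed: there are functions with Fabry gaps, of every finite order, that have an orbit of unbounded wandering domains. The exponents can be taken from any prescribed set whose density tends to zero slowly enough for a certain series to diverge. We also show that the divergence of this series is necessary.
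\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function, with iterates $f^n$ and maximum modulus $M(r)=M(r,f)$. The largest open set in which the iterates form a normal family is the {\it Fatou set} $F(f)$, and its components are the {\it Fatou components}. Such a component $U$ is a {\it wandering domain} if the sets $f^n(U)$ lie in distinct Fatou components, which then make up the {\it orbit} of $U$. We refer to~\cite{Ber} for the basic theory. The {\it order} and {\it lower order} of $f$ are the upper and lower limits of $\log\log M(r)/\log r$ as $r\to\infty$.

Baker~\cite{Ba81} began the search for conditions on $f$ that force all its Fatou components to be bounded; see the survey~\cite{H}. He considered functions of small order. For functions of larger order, a natural hypothesis is that the Taylor series has gaps. Let $\Lambda$ be an infinite set of positive integers and let $N(x)$ be the number of its elements in $[1,x]$. We say that $f$ has {\it exponents in} $\Lambda$ if
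\[
 f(z)=a_0+\sum_{\lambda\in\Lambda}a_\lambda z^\lambda ,
\]
and that $f$ has {\it Fabry gaps} if this holds for a set with $N(x)/x\to0$ as $x\to\infty$.

Fabry gaps alone do not give bounded components. Macintyre~\cite{M} showed that, whenever $\sum_{\lambda\in\Lambda}1/\lambda=\infty$, some transcendental entire function with exponents in $\Lambda$ is bounded on the positive axis, and a small multiple of it has an unbounded attracting basin. For finite order the situation is different. Here Fuchs~\cite{F63}, proving a conjecture of P\'olya~\cite{P}, showed that Fabry gaps imply
\[
 \min_{|z|=r}\log|f(z)|>(1-\eps)\log M(r),
\]
for each $\eps>0$, outside a set of logarithmic density zero. Wang~\cite{W} proved that a function with Fabry gaps, finite order and {\it positive lower order} has no unbounded Fatou components. Rippon and Stallard~\cite[Theorems 1.5(b) and 1.9(d)]{RS12} reached the same conclusion with a regularity condition on $M(r)$ in place of positive lower order. Related results are in~\cite{Si} and~\cite{K}; the latter also discusses a question of Wang about the larger Fej\'er gaps.

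These results leave open the analogue for gap series of Baker's problem.

\begin{quote}
{\it If $f$ has finite order and Fabry gaps, must every Fatou component of $f$ be bounded?}
\end{quote}

We show that the answer is `no', whatever the order. Moreover, as in Macintyre's theorem, the set of exponents can be given in advance and needs no arithmetic structure. Put $E_0=1$ and $E_{n+1}=\exp E_n$.

\begin{theorem}\label{main}
Let $(\delta_n)$ be a non-increasing sequence with
\[
 \sum_{n}\delta_n=\infty ,
\]
and suppose that, for all large $n$, we have $\delta_n\ge n^{-2}$ and
\[
 N(x)\ge\delta_nx,\quad\text{for }E_n\le x\le E_{n+1}.
\]
Then, for each $\rho\in[0,\infty)$, there is a transcendental entire function of order $\rho$, with exponents in $\Lambda$, that has an orbit of wandering domains all of which are unbounded.
\end{theorem}

{\it Remark.} Unbounded wandering domains of functions of order close to $1/2$ were constructed by another method in~\cite{EGP}, without any restriction on the exponents. The functions in Theorem~\ref{main} with $\rho<1/2$ show in particular that small order does not force bounded components, but our concern here is with the gaps.

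The divergence condition in Theorem~\ref{main} cannot be weakened, as the next result shows.

\begin{theorem}\label{sharp}
Let
\[
 \eps_n=\max_{E_n\le x\le E_{n+1}}\frac{N(x)}{x}.
\]
If $\sum_n\eps_n<\infty$, then no transcendental entire function of finite order with exponents in $\Lambda$ has an unbounded Fatou component.
\end{theorem}

To illustrate these theorems, let $\log^*k$ be the least $n$ with $E_n\ge k$. For the sets in the following corollary, $N(x)/x$ is comparable to $n^{-c}$ on $[E_n,E_{n+1}]$, so they all give Fabry gaps.

\begin{corollary}
Let $c>0$, $\rho\in[0,\infty)$ and $\Lambda=\{\lfloor k(\log^*k)^c\rfloor:k\ge2\}$. There is a transcendental entire function of order $\rho$ with exponents in $\Lambda$ and with an unbounded Fatou component if and only if $c\le1$.
\end{corollary}

Section 2 contains the construction that proves Theorem~\ref{main}, and Section~3 contains the proof of Theorem~\ref{sharp}.

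\section{Proof of Theorem~\ref{main}}

Our function will be a sum of polynomials with exponents in $\Lambda$, each of which imitates an explicit model in a thin sector about the positive axis. The models map a small disc at modulus $e^{B_n}$ into a small disc at modulus $e^{B_{n+1}}$, so these discs lie in $F(f)$. If the Fatou components containing them were bounded, then their extent within the sector would be controlled by a second sequence $(T_n)$. We make $(T_n)$ lose a little ground to $(B_n)$ at almost every step, and this leads to a contradiction. The idea of slowing down an orbit by losses with a divergent sum was used by Rippon and Stallard~\cite[Section 3]{RS13} to keep a ray out of the fast escaping set.

We need the following distortion result of Baker~\cite{Ba88}; see~\cite[Lemma 4.1(a)]{RS12}.

\begin{lemma}\label{dist}
Let $U$ be a Fatou component of a transcendental entire function $f$ in which $f^n\to\infty$, and let $z_0,z_1\in U$. Then there exists $C>1$ such that $|f^n(z_0)|\le|f^n(z_1)|^C$ for all large $n$.
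\end{lemma}

We also need a quantitative approximation theorem of M\"untz type. The auxiliary function in its proof is a finite version of a product due to Fuchs~\cite{F46}; see also~\cite{M} and~\cite{MR}.

\begin{lemma}\label{muntz}
Let $X$ exceed a suitable absolute constant, let $0<\delta\le1/2$ with $\delta\log X\ge24$, and suppose that $N(x)\ge\delta x$ for $\sqrt X\le x\le X$. Put $r=X^{-\delta/4}$ and let $\nu,K\le X^{1/10}$ be positive integers. Let $q$ be analytic on $\{|z-1|\le1+2r\}$ with $|q|\le\exp(X^{1/5})$ there. Suppose that $|q(z)|\le1$ for $|z|\le r$, and that $q$ vanishes to order at least $K$ at $0$.

Then there is a polynomial $p(z)=\sum p_\lambda z^\lambda$, where $\lambda$ runs over $\Lambda\cap(\sqrt X,X]$, such that $|p_\lambda|\le X^{3\lambda}$ and
\[
 |z^\nu q(z)-p(z)|\le9Xr^K,\quad\text{for }|z|\le1,\ |\arg z|\le\delta/4 .
\]
\end{lemma}

\begin{proof}
Note that $X^{-1/8}\le r\le e^{-6}$. By the maximum principle, $|q(z)/z^K|\le\exp(2X^{1/5})$ on $\{|z-1|\le1+2r\}$. Let $\tilde q$ be $z^K$ times the Taylor polynomial of $q(z)/z^K$ about $1$ of degree $\lfloor\sqrt X/4\rfloor$. Cauchy's estimates give, for $|z-1|\le1+r$ and $|z|\le1$,
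\[
 |q(z)-\tilde q(z)|\le\frac2r\exp\Big(2X^{1/5}-\frac{r\sqrt X}8\Big)\le r^K .
\]
This applies both in the given sector and in $\{|z|\le r\}$. Hence $\tilde q(z)=\sum q_jz^j$, with $K\le j\le\sqrt X/2$ and $|q_j|\le2r^{-j}$.

Put $\alpha=\delta/4$, let $\mu$ run over the integers $\lambda-\nu$ with $\lambda\in\Lambda\cap(\sqrt X,X]$, and define
\[
 A(\zeta)=\exp\Big(3\zeta-\alpha\zeta\log\frac{\zeta}{2X}\Big)\prod_\mu\frac{\mu-\zeta}{\mu+\zeta},\quad\text{for }\re\zeta\ge0 .
\]
Let $\Gamma$ be the boundary of $\{\re\zeta>0,\ |\zeta|<2X\}$. We claim that $|A(\zeta)|\ge e^{\alpha|\im\zeta|}$ on $\Gamma$. This is clear on the imaginary axis. On the semicircle it holds because $|\im\zeta||\arg\zeta|\ge\frac\pi2|\im\zeta|-\re\zeta$, there are at most $X$ factors, and
\[
 \Big|\frac{\mu+\zeta}{\mu-\zeta}\Big|^2=1+\frac{4\mu\re\zeta}{|\mu-\zeta|^2}\le\exp\frac{4\re\zeta}{X}.
\]
For $j$ as above and $z\neq0$ in the sector, the function
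\[
 I_j(z)=\frac1{2\pi i}\int_\Gamma\frac{A(j)z^\zeta}{(\zeta-j)A(\zeta)}\,d\zeta=z^j+\sum_\mu\frac{A(j)z^\mu}{(\mu-j)A'(\mu)}
\]
therefore satisfies $|I_j(z)|\le2XA(j)$. Partial summation gives $\sum1/\mu\ge\frac12\delta\log X-1$. Since $0<(\mu-j)/(\mu+j)\le e^{-2j/\mu}$, we obtain
\[
 0<A(j)\le\exp\big(j(5+\alpha\log 2X-\delta\log X)\big)\le r^{2j},
\]
so $\sum|q_j|A(j)\le4r^K\le1$. Thus $p(z)=z^\nu\sum_jq_j(z^j-I_j(z))$ gives the required approximation. The bound for its coefficients follows from
\[
 \frac1{|A'(\mu)|}\le2\mu\prod_{1\le k<\mu}\frac{\mu+k}{\mu-k}\prod_{\mu<k\le X}\Big(1+\frac{2\mu}{k-\mu}\Big)\le2\mu\,4^\mu(eX)^{2\mu}\le X^{3\mu}.\qedhere
\]
\end{proof}

We now set up the construction. We may assume that $\delta_n\le1/n$. Indeed, $\sum\min\{\delta_k,1/k\}$ still diverges, since if $\delta_n>1/n$ then its terms with $n/2<k\le n$ add up to at least $1/2$. By monotonicity, there is an $x_0$ such that $N(x)\ge\delta_nx$ for $x_0\le x\le E_{n+1}$. Put
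\[
 \sigma_n=\frac1{10(1+\delta_1+\dots+\delta_n)}\quad\text{and}\quad\varphi_n=\frac\pi{n^4}.
\]
Then $\sigma_n\to0$, $\sigma_n\ge1/(20\log n)$ for large $n$, and $\sum\sigma_n\delta_n=\infty$ by the Abel--Dini theorem.

The steps of the construction are indexed by $n\ge n_0$, where $n_0$ is so large that every inequality below which holds for large $n$ holds for $n\ge n_0$. The symbols $O$ and $o$ refer to $n\to\infty$, and are uniform in all other variables, including $n_0$. We use the logarithmic variable $s=t+i\theta$ throughout.

At the start of step $n$ we are given real numbers $B=B_n$, $T=T_n$ and $w_{n-1}$, and elements
\[
 \nu=\nu_n=\lambda_0<\lambda_1<\dots<\lambda_m\le\nu+B^2
\]
of $\Lambda$, where $m=\lceil B\rceil$. These satisfy
\begin{equation}\label{inv}
\begin{gathered}
 B^{10}\le\nu,\qquad\log\nu\le e^{-n}B,\qquad1\le w_{n-1}\le e^{-n}B,\\
 B\le E_{n-1},\qquad(1+n^{-5})B\le T\le e^{-2n}\nu B .
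\end{gathered}
\end{equation}
We omit the subscript $n$ when only one step is involved. Put
\[
 X=X_n=e^{\sigma_nB},\qquad K=\nu^4,\qquad w=w_n=T+10\log\nu,\qquad\beta_n=B_n+i\varphi_n .
\]
It follows from~\eqref{inv} that $B\ge e^n$ and
\begin{equation}\label{scale}
 \nu^{100}\le\exp(B/n^5)\le X^{\delta_n/100}.
\end{equation}
We call step $n$ {\it special} if $T=(1+n^{-5})B$, and {\it ordinary} otherwise. In each case we define an exponential sum $G_n$ and a model $\Phi_n$.

\medskip
{\it Ordinary steps.} Let $c_j=\prod_{k\ne j}\lambda_k/(\lambda_k-\lambda_j)$, for $0\le j\le m$, and put
\[
 B_{n+1}=\nu(B-w_{n-1})-\log c_0,\qquad G_n(s)=e^{\beta_{n+1}}\sum_{j=0}^mc_je^{\lambda_j(s-\beta_n)} .
\]
The first term of $G_n$ has modulus $e^{\nu(t-w_{n-1})}$. Since $0\le\log c_0\le m\log2\nu\le\nu$, we have
\begin{equation}\label{Bnext}
 (1-2e^{-n})\nu B\le B_{n+1}\le\nu B .
\end{equation}
Let $H=H_n=\min\{(T-B)/2,\ \sigma_n\delta_nB/10\}$, so that $H\ge B/(2n^5)\ge50\log\nu$. Define
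\[
 g(s)=\int_0^{e^s}\frac{\zeta^{K-1}}{(1+\zeta)^K}\,d\zeta,\qquad h(s)=\nu\big(1000\,g(s-T)-\tfrac12g(s-T+H)\big),
\]
\[
 \Phi_n=G_ne^h,\qquad T_{n+1}=\max\big\{(\nu+B^2)T-\tfrac13\nu H,\ (1+(n+1)^{-5})B_{n+1}\big\}.
\]

{\it Special steps.} Put $B_{n+1}=\nu^2$, $G_n(s)=e^{\nu(s-w_{n-1})}$ and
\[
 \Phi_n(s)=G_n(s)+e^{\beta_{n+1}}\chi(v)^K,
\]
where
\[
 v=(\nu e^{s-B})^{n^4}\quad\text{and}\quad\chi(v)=\frac{1-e^{-v^2}}{\sqrt\pi}\int_v^{+\infty}e^{-\zeta^2}\,d\zeta .
\]
Once $\nu_{n+1}$ has been chosen, put $T_{n+1}=\nu_{n+1}\nu T$.

\medskip
In both cases $\nu B/2\le B_{n+1}\le\nu^2$. To choose the exponents for step $n+1$, let $Y=e^{(\rho+3\sigma_n)B}\le E_{n+1}$. The interval $[Y/n^3,Y]$ contains at least $Y/(2n^2)$ elements of $\Lambda$, and it can be covered by at most $2Y/B_{n+1}^2$ intervals of length $B_{n+1}^2$. One of these contains at least $\lceil B_{n+1}\rceil+1$ of the elements, and we take the exponents from there. Thus
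\begin{equation}\label{nunext}
 X_n^2\le n^{-3}e^{(\rho+3\sigma_n)B_n}\le\nu_{n+1}\le e^{(\rho+3\sigma_n)B_n}.
\end{equation}

The conditions~\eqref{inv} now hold at step $n+1$. The first four follow from
\[
 B_{n+1}^{10}\le\nu^{20}\le X,\qquad\log\nu_{n+1}\le(\rho+1)B,\qquad w\le2T\le4e^{-2n}B_{n+1},\qquad\nu^2\le e^B.
\]
For the last, we have $T_{n+1}\le\nu^3\le\nu_{n+1}$ after an ordinary step. After a special step we have $T_{n+1}/(\nu_{n+1}B_{n+1})=T/\nu\le2B^{-9}$ and $T_{n+1}>2B_{n+1}$. In particular, two special steps are never consecutive. To start the induction, take $w_{n_0-1}=1$, $B_{n_0}=e^{2n_0}$ and $T_{n_0}=2B_{n_0}$, and choose the exponents as above with $Y=B_{n_0}^{20}$.

The divergence of $\sum\delta_n$ is used in the next lemma.

\begin{lemma}\label{special}
There are infinitely many special steps.
\end{lemma}

\begin{proof}
Suppose not, and let $y_n=T_n/B_n-1$. For large $n$ we have $y_n>n^{-5}$ and, by~\eqref{Bnext},
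\[
 1+y_{n+1}\le(1+O(e^{-n}))(1+y_n)-\frac{H_n}{3B_n}.
\]
So $(y_n)$ is bounded. Since $H_n/B_n\ge1/(2n^5)$, it follows that, for large $n$,
\[
 y_{n+1}\le y_n-\tfrac14\min\{y_n/2,\ \sigma_n\delta_n/10\}.
\]
Let $S$ be the set of those $n$ for which the minimum is $y_n/2$. Then $\sum_{n\notin S}\sigma_n\delta_n<\infty$. Also, $y_{n+1}\le\frac78y_n$ for large $n\in S$, while $y_n>n^{-5}$. Hence $S$ has only $O(\log n)$ elements below $n$, and $\sum_{n\in S}\delta_n\le\sum_{n\in S}1/n<\infty$. This contradicts the divergence of $\sum\sigma_n\delta_n$.
\end{proof}

The next two lemmas collect the properties of the models.

\begin{lemma}\label{ord}
Let step $n$ be ordinary.
\begin{itemize}
\item[(a)] If $|s-\beta_n|\le1/(2\nu)$, then $|G_n(s)e^{-\beta_{n+1}}-1|\le e/(m+1)!$.
\item[(b)] Up to a factor $1+O(1/\nu)$, the sum $G_n$ equals its first term for $t\le B-2\log\nu+1$, and its last term for $t\ge B+2\log\nu-1$.
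\item[(c)] The coefficient of $e^{\lambda_js}$ in $G_n$ has modulus at most $e^{-\lambda_jw_{n-1}}$. In particular, $|G_n(s)|\le e^{(\nu+B^2)t}$ for $t\ge0$.
\item[(d)] In the strip $|\theta|\le20\varphi_n$ we have $\re h'\ge-0.6\nu$ and $|h'|\le1001\nu$, and also
\[
\begin{array}{ll}
 h,\,h'=O(e^{-\nu}),&\text{for }t\le T-H,\\
 \re h\le-0.4\nu H,&\text{for }t=T,\\
 h'=999.5\nu+o(1),&\text{for }t\ge w-2 .
\end{array}
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The sum $\sum c_je^{\lambda_js}$ is the value at $x=0$ of the polynomial that interpolates $e^{sx}$ at $\lambda_0,\dots,\lambda_m$. By the Hermite--Genocchi formula for the remainder, it differs from $1$ by at most $(2\nu|s|)^{m+1}e^{2\nu|s|}/(m+1)!$.

(b), (c) Let $d_j=\lambda_j-\lambda_0$. Treating the factors with $k<j$ and $k>j$ separately, we find that
\[
 \Big|\frac{c_j}{c_0}\Big|=\frac{\lambda_0}{\lambda_j}\prod_{k\ne0,j}\frac{d_k}{|d_k-d_j|}\le B^{2d_j}\prod_{k>j}\Big(1+\frac{d_j}{k-j}\Big)\le(eB^4)^{d_j}\le\nu^{d_j}.
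\]
Reversing the order of the exponents and using $\lambda_m/\lambda_j\le2$ gives $|c_j/c_m|\le\nu^{d_m-d_j}$ in the same way. This proves (b). The coefficient in (c) has modulus at most $e^{-\nu w_{n-1}}(\nu e^{-B})^{d_j}\le e^{-\lambda_jw_{n-1}}$.

(d) We have $g'(s)=(1+e^{-s})^{-K}$. So, for $|\theta|\le\pi/2$,
\[
 |g'|\le1,\qquad|g'-1|\le Ke^{-t},\qquad\text{and}\qquad|g|,|g'|\le2^{(1-K)/2}\ \text{ if }t\le0 .
\]
Moreover, $0<g'<1$ on the real axis, and $|g''|\le1$ for $|\theta|\le1/2$ by Cauchy's estimate. Hence $\re h'\ge-\nu(\frac12+1001|\theta|)$ and $\re g(H+i\theta)\ge H-\log K-2\ge0.9H$ in the given strip. All the statements in (d) follow.
\end{proof}

\begin{lemma}\label{spec}
Let step $n$ be special.
\begin{itemize}
\item[(a)] We have $|\Phi_n-G_n|\le1$ if $t\le B-2\log\nu$, and also if $\theta$ is within $\varphi_n/8$ of an integer multiple of $2\varphi_n$.
\item[(b)] We have $\Phi_ne^{-\beta_{n+1}}=1+O(e^{-\nu})$ in the rectangle
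\[
 P_n=\{s:B-1<t<T+1,\ |\theta-\varphi_n|<\varphi_n/8\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $|\arg v|\le\pi/8$, integration along the ray through $v$ gives
\[
 \frac1{\sqrt\pi}\Big|\int_v^{+\infty}e^{-\zeta^2}d\zeta\Big|\le0.6\,e^{-|v|^2/2},
\]
and $|1-e^{-v^2}|\le|v|^2$. For such $v$ it follows that $|\chi(v)|\le1/2$ and $|\chi(-v)-1|\le3e^{-|v|^2/2}$. Also, $|\chi|\le1/2$ near $0$. Part (a) follows since $e^{\nu^2}2^{-K}\le1$. In $P_n$ we have $|\arg(-v)|\le\pi/8$, $|v|\ge\nu$ and $|G_n|\le e^{3\nu B}$, which gives (b).
\end{proof}

We now approximate the models using exponents in $\Lambda$.

\begin{lemma}\label{approx}
For each $n$ there is a sum $p_n(s)=\sum a_\lambda e^{\lambda s}$, where $\lambda$ runs over $\Lambda\cap(\sqrt X,X]$, such that $|a_\lambda|\le e^{-\lambda B/2}$ and
\[
 |G_n+p_n-\Phi_n|\le1,\quad\text{for }t\le w+1,\ |\theta|\le20\varphi_n .
\]
\end{lemma}

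\begin{proof}
Put $z=e^{s-w-1}$ and $q(z)=e^{-\nu^3}z^{-\nu}(\Phi_n-G_n)$. We check the hypotheses of Lemma~\ref{muntz} on $q$, with $\delta=\delta_n$, using~\eqref{scale}.

In an ordinary step, $z^{-\nu}G_n$ is a polynomial in $z$. It is bounded by $e^{\nu^3}$ on $\{|z|\le3\}$, by Lemma~\ref{ord}(c). The two upper limits of integration that occur in $h$ are positive multiples of $z$, with factors at most $e\nu^{10}X^{\delta/10}\le r^{-1/2}$. For $|z-1|\le1+2r$ they therefore lie in the half-plane $\re\zeta\ge-1/2$, where the integrand is at most $2$ in modulus. So $h$ is an analytic function of $z$ on this disc, with $|h|\le X^{1/10}$. It vanishes to order at least $K$ at $0$, and $|h|\le1001\nu\,3^{1-K}$ for $|z|\le r$. Thus $q=e^{-\nu^3}z^{-\nu}G_n(e^h-1)$ has the required properties.

In a special step, $q$ is entire and vanishes to order at least $2n^4K-\nu\ge K$ at $0$. For $|z|\le3$ we have $|v|\le e^{3B/n}\le X^{1/20}$. Since $|\chi(v)|\le4e^{3|v|^2}$, we obtain $|q|\le\exp(X^{1/5})$ on $|z|=3$. On $|z|=r$ we have $t\le B-2\log\nu$, so $|q|\le e^{-\nu^3}r^{-\nu}\le1$ by Lemma~\ref{spec}(a). Both bounds extend inside the circles by the maximum principle.

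Let $p$ be given by Lemma~\ref{muntz} and put $p_n(s)=e^{\nu^3}p(z)$. The result follows, because $20\varphi_n\le\delta_n/4$, $9Xe^{\nu^3}r^K\le1$ and $e^{\nu^3}X^{3\lambda}e^{-\lambda(w+1)}\le e^{-\lambda B/2}$ for $\lambda>\sqrt X$.
\end{proof}

We define $f(z)=\sum a_\lambda z^\lambda$ by
\[
 f(e^s)=\sum_{n\ge n_0}\big(G_n(s)+p_n(s)\big).
\]
The sums on the right have disjoint sets of exponents, all in $\Lambda$. For the exponents of $p_n$, the quotient $\lambda\log\lambda/\log(1/|a_\lambda|)$ is at most $2\sigma_n$. For those of $G_{n+1}$, it is at most $(\log\lambda)/w_n\le\rho+o(1)$. For $\lambda=\nu_{n+1}$ it equals $(\log\nu_{n+1})/w_n$, which tends to $\rho$ along the special steps $n$, by~\eqref{nunext}. So $f$ is a transcendental entire function of order $\rho$ with exponents in $\Lambda$.

For $t\ge w_{n-1}+1$, the terms from the steps before step $n$ have total modulus at most
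\[
 \exp(2\nu^{1/2}t)\le\exp\big(2\nu^{1/2}B(t-w_{n-1})\big),
\]
since their exponents are at most $X_{n-1}\le\nu^{1/2}$. For $t\le B_n/4$, the terms of $p_n$ and of all later steps have total modulus at most $1$. Hence
\begin{equation}\label{max}
 \log M(e^t)\le\nu_nt,\quad\text{for }w_{n-1}+1\le t\le B_n/4 .
\end{equation}
Let
\[
 Z_n=\{s:w_{n-1}+1\le t\le w_n+1,\ |\theta|\le20\varphi_n\}.
\]
Since $w_n+1\le B_{n+1}/4$, the same estimates and Lemma~\ref{approx} give
\begin{equation}\label{model}
 |f(e^s)-\Phi_n(s)-G_{n+1}(s)|\le e^{\nu_n(t-w_{n-1})/10},\quad\text{for }s\in Z_n .
\end{equation}
The bound for the coefficients of $G_{n+1}$ also shows that
\begin{equation}\label{next}
 |G_{n+1}(s)|\le1,\quad\text{for }t\le w_n-1 .
\end{equation}

From now on we identify subsets of the strip $|\theta|<1$ with their images under $z=e^s$. Let $D_n=\{s:|s-\beta_n|<1/(2\nu_n)\}$, and note that $D_n\subset P_n$ if step $n$ is special.

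\begin{lemma}\label{discs}
We have $f(D_n)\subset D_{n+1}$, and $f(P_n)\subset D_{n+1}$ if step $n$ is special. The sets $D_n$ lie in distinct Fatou components.
\end{lemma}

\begin{proof}
By~\eqref{model},~\eqref{next} and Lemmas~\ref{ord} and~\ref{spec}, in the sets in question we have
\[
 |f(e^s)e^{-\beta_{n+1}}-1|\le\frac e{(m+1)!}+O(e^{-\nu})=o(e^{-(\rho+1)B})=o(1/\nu_{n+1}).
\]
This proves the inclusions. So the iterates tend to infinity uniformly in $D_n$, and $D_n\subset F(f)$. Since $B_{n+1}/B_n\to\infty$, Lemma~\ref{dist} shows that no Fatou component contains two of the sets $D_n$.
\end{proof}

It remains to show that these components are unbounded. We know little about $f$ outside the rectangles $Z_n$, so we construct curves on which $\re f<0$ to act as barriers. Call an interval $I\subset(-3\varphi_n,3\varphi_n)$ {\it admissible} at step $n$ if it has length $\nu_n^{-1/5}$ and, when the step is special, lies within $\varphi_n/10$ of an integer multiple of $2\varphi_n$.

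\begin{lemma}\label{barrier}
Let $I$ be admissible at step $n$. There is a continuous function $\theta(t)$ on $[w_{n-1}-1,w-2]$, with $|\theta(t)|\le12\varphi_n$, that has the following properties. Here $I'$ is the interval of length $\nu_{n+1}^{-1/5}$ centred at $\theta(w-2)$.
\begin{itemize}
\item[(a)] We have $\theta(t)\in I$ for $t\le B$, and $\theta(t)$ is constant if the step is special.
\item[(b)] On the graph of $\theta(t)$ we have $\re G_n<0$ for $t\le w_{n-1}+1$.
\item[(c)] We have $\re\Phi_n\le-e^{\nu(t-w_{n-1})/5}$ on the graph for $t\ge w_{n-1}+1$, and also on the rectangle $[w-2,w+1]\times I'$.
\item[(d)] The interval $I'$ is admissible at step $n+1$. If step $n$ is ordinary, then $I'\subset(-\varphi_{n+1}/10,\varphi_{n+1}/10)$.
\end{itemize}
\end{lemma}

\begin{proof}
The length of $I'$ is $o(1/\nu)$, by~\eqref{scale} and~\eqref{nunext}. In a special step, choose a constant $\theta\in I$ with $e^{i\nu\theta}=-1$. The result then follows from Lemma~\ref{spec}(a) and the fact that the next step is ordinary.

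Suppose that the step is ordinary. Write $G_n(s)=e^{\nu s}Q(e^s)$, where $Q$ is a polynomial of degree at most $B^2\le\nu^{1/5}$. There is an open interval $J\subset I$ of length $\nu^{-1/2}$ such that $Q$ has no zeros in the sector $\arg z\in J$. As this sector is convex, $\arg Q$ varies by at most $\pi B^2$ in it. If $\arg z$ lies in the middle third $J'$ of $J$, then $|zQ'(z)/Q(z)|\le4B^2\nu^{1/2}=o(\nu)$.

Let $t_1=B+2\log\nu\le T-H$. By Lemma~\ref{ord}(b), there is a branch $L$ of $\log\Phi_n$ on the union of
\[
 \Sigma_1=[w_{n-1}-1,t_1]\times J'\quad\text{and}\quad\Sigma_2=[t_1,w+1]\times[-20\varphi_n,20\varphi_n].
\]
We have $L'=\nu+o(\nu)$ in $\Sigma_1$ and, by Cauchy's estimate, $L'=\lambda_m+h'+o(1)$ in $\Sigma_2$. So $\re L'\ge\nu/3$ throughout.

On the left side of $\Sigma_1$, within $O(1/\nu)$ of its midpoint, there is a point where $\Phi_n<0$. Follow the level curve of $\im L$ from this point. Until it meets a horizontal side, this curve is a graph $\theta=\theta(t)$, along which $\re L$ increases at a rate of at least $\nu/3$ with respect to $t$. For $t\le t_1$, the function $\theta(t)$ varies by at most $(\pi B^2+1)/\nu=o(\nu^{-1/2})$, so the curve crosses $\Sigma_1$. This gives (a), and (b) follows since $h=o(1)$ there.

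On the real axis $h$ is real, so $\im L$ varies by only $o(1)$ on $[t_1,w+1]$. Hence, as long as the curve remains in $\Sigma_2$,
\[
 \Big|\int_0^{\theta(t)}\re L'(t+iy)\,dy\Big|\le\Big|\int_0^{\theta(t_1)}\re L'(t_1+iy)\,dy\Big|+o(1)\le4\nu\varphi_n .
\]
Therefore $|\theta(t)|\le12\varphi_n$, and the curve reaches $t=w-2$. There $\re L'\ge1000\nu$, so $|\theta(w-2)|\le\varphi_n/250$, which gives (d).

Finally, $\re L=o(1)$ at $t=w_{n-1}$, so $\re L\ge\nu(t-w_{n-1})/3-1$ on the rest of the curve. On $[w-2,w+1]\times I'$ the derivative $L'$ differs by $o(1)$ from a positive constant comparable to $\nu$. So $\im L$ varies by $o(1)$ there, and (c) follows.
\end{proof}

Fix $n$ and an admissible interval $I$. Apply Lemma~\ref{barrier} to $I$, then to $I'$ at step $n+1$, and so on. For each $k\ge n$, join the graphs from steps $k$ and $k+1$ by a line segment over $[w_k-2,w_k-1]$. We obtain the graph of a continuous function on $[w_{n-1}+1,\infty)$, which lies in $\bigcup_{k\ge n}Z_k$. Over $[w_k-2,w_k+1]$ it lies in the rectangle in part (c) for step $k$. In $Z_k$ we have $\re G_{k+1}\le1$ on this graph, by~\eqref{next} and part (b) for step $k+1$. So~\eqref{model} and part (c) show that $\re f(e^s)<0$ on the whole graph.

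Let $\Omega_n$ be the component of
\[
 \{s:t>B_n-2\log\nu_n,\ \re f(e^s)>0\}
\]
that contains $D_n$. It lies between the two graphs obtained from the admissible intervals centred at $\pm2\varphi_n$. Since every special step is preceded by an ordinary one, we deduce that $\Omega_n\subset\bigcup_{k\ge n}Z_k$ and
\begin{equation}\label{narrow}
 |\theta|\le\varphi_k/10,\quad\text{if }s\in\Omega_n\cap Z_k,\ t\le T_k,\text{ and step }k>n\text{ is special}.
\end{equation}
Let $U_n$ be the component of $\Omega_n\cap F(f)$ that contains $D_n$.

\begin{lemma}\label{cover}
If $U_n$ is bounded, then $U_{n+1}\subset f(U_n)$.
\end{lemma}

\begin{proof}
At a point of $\partial\Omega_n$, either $\re f(e^s)=0$ or $t=B-2\log\nu$. In the second case,~\eqref{model},~\eqref{next} and Lemmas~\ref{ord} and~\ref{spec} give
\[
 \log|f(e^s)|\le\nu(B-w_{n-1})-2\nu\log\nu+2\le B_{n+1}-\nu<B_{n+1}-2\log\nu_{n+1}.
\]
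In both cases $f(e^s)\notin\Omega_{n+1}$. So the component $V$ of $f^{-1}(U_{n+1})$ that contains $D_n$ lies in $\Omega_n\cap F(f)$, and hence in $U_n$. As $V$ is bounded, $f:V\to U_{n+1}$ is proper and therefore onto.
\end{proof}

\begin{lemma}\label{upper}
Let $j\ge k$, and let $s\in\Omega_k$ with $t\le T_j$.
\begin{itemize}
\item[(a)] If step $j$ is ordinary, then $\log|f(e^s)|\le T_{j+1}$.
\item[(b)] If step $j$ is special and $j>k$, then $\log|f^2(e^s)|\le T_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the notation of step $j$. If $t\le w_{j-1}+1$, then~\eqref{max} gives
\[
 \log|f(e^s)|\le\nu B/2\le\min\{T_{j+1},\nu T\}.
\]
Otherwise $s\in Z_j$, and $|f(e^s)|\le|\Phi_j(s)|+2e^{\nu T/10}$.

In case (a), $\log|\Phi_j(s)|\le(\nu+B^2)t+\re h(s)$. By Lemma~\ref{ord}(d), the right side increases with $t$, so it is at most $(\nu+B^2)T-0.4\nu H$. Since $H\le T/2$, this gives $\log|f(e^s)|\le(\nu+B^2)T-\nu H/3\le T_{j+1}$.

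In case (b),~\eqref{narrow} and Lemma~\ref{spec}(a) give $\log|f(e^s)|\le\nu T$. Since $w_j+1\le\nu T\le B_{j+1}/4$, it follows from~\eqref{max} that $\log|f^2(e^s)|\le\nu_{j+1}\nu T=T_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{discs}, it is enough to show that every $U_n$ is unbounded. Suppose that some $U_n$ is bounded. By Lemma~\ref{cover}, $U_k$ is bounded and $U_{k+1}\subset f(U_k)$ for all $k\ge n$.

Call a pair $(k,j)$ with $j\ge k\ge n$ {\it good} if $\log|z|\le T_j$ for all $z\in U_k$. Good pairs exist, since $T_j\to\infty$. Let $(k,j)$ be good. By Lemma~\ref{upper}, if step $j$ is ordinary then $(k+1,j+1)$ is good, and if step $j$ is special and $j>k$ then $(k+2,j+1)$ is good. Thus $j-k$ is unchanged at ordinary steps and falls by one at special steps. By Lemma~\ref{special}, we eventually reach a good pair $(k,k)$ for which step $k$ is special. But $P_k\subset U_k$, by Lemma~\ref{discs}, and $P_k$ contains points with $\log|z|>T_k$. This contradiction completes the proof.
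\end{proof}

\section{Proof of Theorem~\ref{sharp}}

We follow the method of~\cite[Section 2]{RS13}, where an estimate of Beurling gives a local lower bound for $|f|$ and the resulting losses are summed along an orbit. Here the local bound must take account of the gaps. The first part of its proof is a form of the classical interpolation method of P\'olya and Leont'ev for exponential sums.

\begin{lemma}\label{local}
There is an absolute constant $C$ with the following property. Let $0<\delta\le1\le b$, and let $P$ be a polynomial with $P(0)=0$ that has at most $\delta x+b$ non-zero terms of degree at most $x$, for each $x>0$. Suppose that $r_1<r_2$, $M(r_1,P)\ge e^e$ and
\[
 \log(r_2/r_1)\ge C\big(\delta\log\log M(r_2,P)+b^2/\delta\big).
\]
Then every curve in $\{r_1\le|z|\le r_2\}$ that joins the two boundary circles contains a point where $|P|>2M(r_1,P)$.
\end{lemma}

\begin{proof}
Put $p(s)=P(e^s)$, $A=b^2/\delta$ and $h=30\delta$. We first show that, for $v=e^{\pm i\pi/8}$, $\tau\ge0$ and every complex $c$,
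\begin{equation}\label{cone}
 |p(c-\tau v)|\le e^{12A}\max_{|s-c|\le h}|p(s)| .
\end{equation}
We may assume that $\tau\ge h$. Let $L(w)=\prod(1-w^2/\lambda^2)$, taken over the exponents of $P$. Partial summation gives
\[
 \log|L(w)|\le\pi\delta|w|+b\log(1+|w|^2)\le\pi\delta|w|+2b|w|^{1/2}\le5\delta|w|+A .
\]
Also, $|L|\ge1$ on the boundary $\Gamma$ of the sector $|\arg\zeta|<\pi/4$. The polynomial
\[
 \Psi(w)=\frac1{2\pi i}\int_\Gamma\frac{L(\zeta)-L(w)}{(\zeta-w)L(\zeta)}\,e^{-\tau v\zeta}\,d\zeta=\sum_k\psi_kw^k
\]
equals $e^{-\tau v\lambda}$ at each exponent $\lambda$. Hence $p(c-\tau v)=\sum_k\psi_kp^{(k)}(c)$.

The fraction in the integral is at most $2\exp(5\delta(|w|+2)+A)$ in modulus; when $|\zeta-w|<1$ this follows from the maximum principle in $w$. Moreover, $|e^{-\tau v\zeta}|\le e^{-\tau|\zeta|/3}$ on $\Gamma$, and $1/\tau\le A/30$. So $|\Psi(w)|\le\frac12e^{12A+5\delta|w|}$, and therefore $k!\,|\psi_k|\le\frac12e^{12A}(5e\delta)^k$. Cauchy's estimates for $p^{(k)}(c)$ now give~\eqref{cone}.

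Suppose that the lemma fails for a curve $\gamma$. Let $\gamma^*=\{s:e^s\in\gamma\}$ and $u=\log|p|-\log(2M(r_1,P))$, so that $u\le0$ on $\gamma^*$. Beurling's estimate~\cite[page 96]{Beu} provides an absolute constant $\kappa>1$ such that a non-negative subharmonic function in the disc $D(c,\kappa h)$, which vanishes somewhere on each concentric circle of radius between $h$ and $\kappa h$, is at most one fifth of its supremum on $\overline D(c,h)$. Suppose that $\overline D(c,h)$ meets $\gamma^*$, that $\overline D(c,\kappa h)$ lies in the strip $\log r_1<\re s<\log r_2$, and that $V$ is a component of $D(c,\kappa h)\setminus\gamma^*$. Applying the estimate to the function equal to $u^+$ in $V$ and to $0$ elsewhere, we obtain
\begin{equation}\label{beur}
 \sup_Vu^+\ge5u(s),\quad\text{for }s\in V\cap\overline D(c,h).
\end{equation}

Put $\ell=\log(r_2/r_1)$, $J=\lceil2\log\log M(r_2,P)\rceil$ and $d=(J+1)\kappa h$. If $C$ is large, then $\ell\ge1000(d+A)$. By Schwarz's lemma, there is a point $s_0$ on the central line of the strip with $u(s_0)\ge\ell/2-\log2\ge24A$.

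For each choice of $v$ we construct a path from $s_0$ that avoids $\gamma^*$. Having reached a point $s_j$ with $u(s_j)\ge2^j\cdot24A$, move in the direction $v$ to the first point $c$ for which $\overline D(c,h)$ meets $\gamma^*$; possibly $c=s_j$. Let $V$ be the component of $D(c,\kappa h)\setminus\gamma^*$ that contains $c$. Then $V\cap\overline D(c,h)$ contains a point where $u\ge u(s_j)/2$. This is trivial if $c=s_j$, and otherwise it follows from~\eqref{cone}, since then $D(c,h)\subset V$. By~\eqref{beur}, we can make a detour within $V$ to a point $s_{j+1}$ with $u(s_{j+1})\ge2u(s_j)$. We stop as soon as the straight moves have total length $\ell/4$.

Since $u\le\log M(r_2,P)<2^J$ in the strip, there are fewer than $J$ detours. So the path stays within $d$ of the segment $[s_0,s_0+\ell v/4]$ and ends within $d$ of its far endpoint. In particular, all the discs used lie in the strip.

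Choose an integer $k\ge1$ so that the segment for $v=e^{i\pi/8}$ and the translate by $2\pi ik$ of the segment for $v=e^{-i\pi/8}$ cross within distance $9$ of their midpoints. Since $\ell\ge1000(d+1)$, the corresponding paths also cross. As $\gamma^*$ has period $2\pi i$, we obtain a path from $s_0$ to $s_0+2\pi ik$ that avoids $\gamma^*$. Its image under the exponential is a closed curve in the annulus, with winding number $k$ about $0$, that does not meet $\gamma$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $f$ have exponents in $\Lambda$ and order less than $\rho<\infty$. For large $r$, put $x=\log r$,
\[
 \delta(r)=\max\Big\{x^{-1/4},\ \sup_{x^{1/8}\le y\le r^\rho}\frac{N(y)}y\Big\},\qquad\eta(r)=2C\Big(\delta(r)\frac{\log\log M(r)}{x}+x^{-1/2}\Big).
\]
Then $\eta(r)\to0$ as $r\to\infty$. Let $P(z)=\sum_{1\le\lambda\le r^\rho}a_\lambda z^\lambda$. Cauchy's estimates on the circle $|z|=er$ give $|f-P|\le|a_0|+1$ for $|z|\le r$. We apply Lemma~\ref{local} with $\delta=\delta(r)$ and $b=x^{1/8}$. For large $r$, and each curve $\gamma$ that joins the circles of radii $r^{1-\eta(r)}$ and $r$ about $0$, this gives
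\begin{equation}\label{curve}
 \max_\gamma|f|\ge M(r^{1-\eta(r)}).
\end{equation}

Take $R_0$ large, and define $\eta_k=\eta(R_k)$, $R_{k+1}=M(R_k^{1-\eta_k})$ and $x_k=\log R_k$. Since $\eta_k\le1/2$, we have $R_{k+1}\ge R_k^2$ and hence $R_{k+2}\ge M(R_k)$. Thus
\[
 q_k:=\frac{\log\log M(R_k)}{x_k}\le\min\Big\{\rho,\ \frac{\log x_{k+2}}{x_k}\Big\}.
\]
Consider those $k$ for which $E_n\le x_k<E_{n+1}$. For all but the last two of them, $q_k\le E_n/x_k$. As $x_{k+1}\ge2x_k$, the sum of $q_k$ over these $k$ is at most $2+2\rho$. For these $k$ we also have
\[
 \delta(R_k)\le x_k^{-1/4}+\eps_{n-1}+\eps_n+\eps_{n+1}+\eps_{n+2}.
\]
Since $\sum\eps_n<\infty$, it follows that $\sum_k\eta_k\le1/2$ if $R_0$ is large enough.

Put $r_0=R_0^{1/4}$ and $r_{k+1}=M(r_k)$. We have $M(r^c)\ge M(r)^c$ for all $c>1$ and all large $r$; see~\cite[Lemma 2.1]{RS12}. Hence, by induction,
\[
 (1-\eta_k)\frac{\log R_k}{\log r_k}\ge4\prod_{j\le k}(1-\eta_j)\ge2 .
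\]
So, by~\eqref{curve}, the image of any curve joining the circles of radii $r_k$ and $R_k$ has a subcurve in $\{r_{k+1}\le|z|\le R_{k+1}\}$ that joins the two boundary circles. By compactness, each curve joining the circles of radii $r_0$ and $R_0$ therefore contains a point $z_0$ with $|f^k(z_0)|\ge r_k$ for all $k$.

Now suppose that $U$ is an unbounded Fatou component, and fix $z_1\in U$. Take $r_0=M(R)$, where $R>|z_1|$ is large. Then $U$ contains such a curve, and hence such a point $z_0$, so $f^k\to\infty$ in $U$. But $|f^k(z_1)|\le r_{k-1}$ for $k\ge1$, and $\log r_k/\log r_{k-1}\to\infty$. This contradicts Lemma~\ref{dist}.
\end{proof}

\end{document}
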